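\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbf R}\def\C{\mathbf C}\def\E{\mathbf E}
\def\eps{\varepsilon}\def\Pol{\mathsf P}\def\Exp{\mathsf E}
\def\CL{\mathcal L}\def\CA{\mathcal A}\def\CI{\mathcal I}\def\CR{\mathcal R}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\Cov{\operatorname{Cov}}

\begin{document}
\title{Failure of Ergodicity for the Non-Markovian\\ Langevin Equation out of Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a confined particle which is linearly coupled to two heat baths with memory. For any two distinct temperatures, we construct a convex potential and non-degenerate baths for which the particle oscillates forever without forgetting its phase. Relaxation to a steady state then fails, as does mixing, and in two dimensions the steady state is not unique. The memory kernels are bounded by $t^{-3/2+o(1)}$. The result is sharp in two ways: such oscillations are impossible at equal temperatures, and they are impossible if the exponent $3/2$ is increased.
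\end{abstract}

\tableofcontents

\section{Introduction and main result}

This paper is concerned with the long-time behaviour of a particle in contact with two heat baths. Once the baths are eliminated \cite{FKM}, its position and momentum $x=(q,p)$ obey the non-Markovian, or generalised, Langevin equation
\begin{equation}\tag{GLE}\label{GLE}
\dot q=p,\qquad \dot p=-V'(q)-\sum_{m=1,2}\Bigl(\gamma_m p+\int_{-\infty}^t k_m(t-s)\,p_s\,ds\Bigr)+\eta .
\end{equation}
Bath $m$ has temperature $T_m>0$ and spectral density
\[
J_m(\xi)=2\gamma_m+\int_\R k_m(t)e^{-i\xi t}\,dt .
\]
Each bath obeys the fluctuation--dissipation relation, so that $\eta$ is the centred stationary Gaussian noise with spectral density $S=T_1J_1+T_2J_2$.

When $T_1=T_2$, the Gibbs measure is stationary, and Jak\v si\'c and Pillet \cite{JP97,JP98} proved return to equilibrium for a large class of baths. In the introduction of \cite{Hai}, where he develops an ergodic theory for equations driven by fractional noise, Hairer points to the non-equilibrium version of their theorem as an open problem. His own method does not reach it, because the friction also has memory.

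The known results suggest a positive answer. For special couplings which make the dynamics Markovian, convergence to a unique steady state holds even for chains and networks of oscillators \cite{EPR,RT,CEHR}. For a single bath with power-law memory, uniqueness results are given in \cite{GHMN,HMN}. A bath with a gap in its spectrum can fail to thermalise a particle \cite{DW}, but this already happens in equilibrium. We exclude every degeneracy of that kind by working under the following assumptions.

\begin{itemize}
\item[\textbf{A1}] \emph{Non-degenerate baths.} For $m=1,2$, one has $\gamma_m>0$, the kernel $k_m$ is even, continuous, bounded and integrable, and $\inf J_m>0$.
\item[\textbf{A2}] \emph{Confinement.} The function $N(q)=q-V'(q)$ is smooth and bounded, with bounded derivatives of all orders.
\end{itemize}

The particle thus feels friction at all frequencies, the noise contains a white component, and the mean energy stays bounded. Our main result is that the answer to the problem is nevertheless negative, however small the temperature difference. States and steady states are defined in Section~\ref{s:general}; as in \cite{Hai}, they may not anticipate the noise.

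\begin{theorem}[Distinct temperatures]\label{t:main}
For every $T_1\ne T_2$ there exist a uniformly convex potential $V(q)=\frac12q^2+\lambda\sigma^{-2}\sin(\sigma q)$, baths satisfying \textbf{A1} and
\begin{equation}\label{e:decay}
|k_m(t)|\le C_\alpha|t|^{-\alpha}\qquad\text{for every }0<\alpha<3/2,
\end{equation}
and numbers $\omega,A_*>0$, such that the following holds.
\begin{enumerate}
\item For every sufficiently small $r>0$, any solution with past $p_s=r\cos\omega s$, $s\le0$, satisfies
\[
\limsup_{L\to\infty}\frac2L\int_0^L\E p_t\,\cos\omega t\,dt\ge A_* .
\]
In particular, the law of $x_t$ does not converge.
\item There is a state which is $2\pi/\omega$-periodic but not stationary.
\item The solution started at rest has among its limit points a steady state in which the spectral measure of $p$ has an atom at $\omega$. This steady state is not mixing.
\item In two dimensions, with potential $V(q^1)+V(q^2)$ and the same baths acting independently on each coordinate, there is a continuum of steady states.
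\end{enumerate}
\end{theorem}

Two much easier results show that both the temperature difference and the slow decay in \eqref{e:decay} are needed.

\begin{theorem}[Equal temperatures]\label{t:eq}
Assume \textbf{A1}, \textbf{A2} and $T_1=T_2$. Then the Gibbs steady state is mixing, and $L^{-1}\int_0^Lp_te^{-i\omega t}dt\to0$ in $L^1$ for every initial condition and every $\omega$.
\end{theorem}

\begin{theorem}[Faster decay]\label{t:fast}
Assume \textbf{A1}, \textbf{A2} and $|k_m(t)|\le C|t|^{-\alpha}$ for some $\alpha>3/2$. Then, for all temperatures, there is a unique steady state. It is mixing, and every solution converges to it in law.
\end{theorem}

\begin{remark}
The proofs of the last two theorems use known ideas. Our hypotheses differ from those of \cite{JP98}, so we give the short version of their argument that applies here, together with a forward--backward decomposition in the manner of \cite{LZ}. Theorem~\ref{t:fast} uses the Girsanov method of \cite{EMS,HMN}.
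\end{remark}

\begin{remark}
The threshold has a counterpart for chains with infinite memory. Square summable variations imply uniqueness \cite{JO}, while the multiscale examples of Bramson and Kalikow \cite{BK}, refined in \cite{BHS}, show that slower decay does not. We borrow from them the idea of adding memory one scale at a time. They are free to choose a non-linear dependence on the past, such as a majority rule. Here the memory has to be linear, dissipative, and accompanied by its thermal noise. The symmetry that is broken is the continuous one of time translation.
\end{remark}

\subsection{Idea of proof and structure of the paper}

Between baths at different temperatures, an anharmonic oscillator can do work on a periodic force. This is the principle of the maser as a heat engine \cite{SS}. If one bath contains a sharp resonance at the frequency of that force, the resonance is excited and oscillates with a slowly diffusing phase.

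An oscillator which remembers its phase for a time $\tau$ can be locked \cite{Adl} by a periodic force of size roughly $\tau^{-1/2}$. A second resonance, narrower and much more weakly coupled, supplies this force from the past of the particle and makes the phase diffuse more slowly still. We repeat this infinitely often. The kernel then has mass about $\tau^{-1/2}$ at times of order $\tau$, which explains \eqref{e:decay}. Most of the work goes into showing that the constants do not deteriorate along the way.

Section~\ref{s:general} sets up the equation and proves Theorems~\ref{t:eq} and \ref{t:fast}. The engine is built in Section~\ref{s:engine}. The induction is formulated in Section~\ref{s:ind} and carried out in Section~\ref{s:step}. Section~\ref{s:proof} contains the proof of Theorem~\ref{t:main} and some open questions.

\section{General theory}\label{s:general}

\subsection{Preliminary definitions and notations}

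Write $\gamma$, $k$, $J$ for the sums of the $\gamma_m$, $k_m$, $J_m$. We call a random variable \emph{adapted at time $t$} if it is conditionally independent of $\eta$, given the restriction of $\eta$ to $(-\infty,t]$.

\begin{definition}
An \emph{initial condition} consists of $q_0$ and $(p_s)_{s\le0}$, adapted at time $0$, with uniformly bounded second moments. A \emph{state} is the law of a solution $(x_t)_{t\in\R}$ with bounded second moments such that $(x_s)_{s\le t}$ is adapted at time $t$, for every $t$. A \emph{steady state} is a stationary state.
\end{definition}

Let $G$ be the function on $\R_+$ with Laplace transform
\[
\tilde G(z)=\bigl(z^2+z\gamma+z\tilde k(z)+1\bigr)^{-1}.
\]
Since $\Re(\gamma+\tilde k(i\xi))=J(\xi)/2>0$, the denominator has no zero with $\Re z\ge0$. By the Paley--Wiener theorem \cite[Ch.~3]{GLS}, $G$ and $G'$ belong to $L^1$ and depend continuously on $(\gamma,k)\in\R\times L^1$. The same is true of $\int_t^\infty G=G'+\gamma G+k*G$. For $t\geq 0$, \eqref{GLE} is equivalent to
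\begin{equation}\label{e:duh}
q_t=q^{\rm free}_t+\int_0^tG(t-s)\bigl(N(q_s)+\eta_s\bigr)ds,\qquad
q^{\rm free}_t=q_0\int_t^\infty G+p_0G(t)-(G*f)(t),
\end{equation}
where $f_t=\int_{-\infty}^0k(t-s)p_s\,ds$. Hence $x_t$ is the sum of a term tending to $0$ in $L^2$, a bounded term, and a Gaussian term of bounded variance. We will use two standard facts.

\emph{Compactness.} Consider a sequence of states, or of time shifts of a solution by amounts tending to infinity. We allow the kernels to vary and converge in $L^1$, and we allow additional deterministic forces that tend to $0$ uniformly. By \eqref{e:duh} the sequence is tight, and its limit points are states of the limiting equation. To see that adaptedness survives, note that it means that the future increments of the innovation Wiener process of $\eta$ are independent of the joint past. The causal factor of $S$ depends continuously on $S$ in the Wiener algebra, so this passes to the limit. In particular, steady states exist by time averaging.

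\emph{Change of measure.} Since $\inf S>0$, we can write $\eta=\sigma_0\dot W+\eta'$, with $W$ a Wiener process independent of $\eta'$. We draw $(W,\eta')$ conditionally on $\eta$, independently of the solution. By Girsanov's theorem for $W$, an additional non-anticipating force $g$ changes the law of the solution by a relative entropy of at most $C\,\E\int g^2dt$. The \emph{overlap} of two probability measures is the mass of their minimum. Relative entropy at most $h$ implies overlap at least $\max\{\frac12e^{-h},1-\sqrt h\}$.

\subsection{Ergodic properties}

\begin{proof}[Proof of Theorem~\ref{t:fast}]
Realise two solutions $x,\bar x$ with the same $\eta'$, independently given $\eta'$. Set $U=N(q)+\eta$ and define $\bar U$ similarly. Let $\mathcal F_n$ be generated by $\eta'$ and by the two pasts up to time $n$. Restarting \eqref{e:duh} at time $n$, we see that the conditional laws of $U$ and $\bar U$ on $[n,\infty)$ have relative entropy at most $h_n=C\|q^{\rm free}-\bar q^{\rm free}\|^2_{L^2(n,\infty)}$. Moreover,
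\[
\E h_n\le C+C\int_0^\infty\Bigl(\int_t^\infty|k|\Bigr)^2dt<\infty
\]
uniformly in $n$, so $\liminf h_n<\infty$ almost surely. By martingale convergence, $|\mathbf 1_A(U)-\mathbf 1_A(\bar U)|<1$ almost surely for each tail event $A$, so the two indicators agree.

It follows that the laws of $U$ and $\bar U$ on $[t,\infty)$ merge in total variation. By \eqref{e:duh}, $x_{2t+\cdot}$ is a fixed functional of $U|_{[t,\infty)}$, up to an error tending to $0$. This gives uniqueness and convergence.

Taking two copies of the steady state shows that its tail events are $\eta'$-measurable. When computing the limit of $\E[F\cdot F'(x_{t+\cdot})]$ for bounded $F$ and bounded continuous local $F'$, we may replace $F$ by its conditional expectation on the tail, hence by a function of $\eta'$. Mixing now follows from that of the Gaussian process $\eta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:eq}]
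Draw $x_0$ from the Gibbs distribution, independently of a noise $\eta^0$ with spectral density $S$, and solve for $t\in\R$
\[
\dot p=-V'(q)-\gamma\operatorname{sgn}(t)\,p-\int_0^tk(t-s)p_s\,ds+\eta^0 .
\]
This process is stationary and invariant under $(q_t,p_t)\mapsto(q_{-t},-p_{-t})$. Indeed, replacing $J(\xi)d\xi$ by finitely many atoms gives a finite Hamiltonian system in its Gibbs state, and the time-integrated equation passes to the limit by Gronwall's lemma. By the compactness statement above, the process is a steady state. This is the Gibbs steady state.

By the Rokhlin--Sinai theorem \cite{RS}, the Pinsker $\sigma$-field of the time-one shift is contained in both the past and the future of $x$, and its triviality implies mixing. An event in it is therefore a function of $(x_0,\eta^0|_{\R_-})$ and also of $(x_0,\eta^0|_{\R_+})$. It is thus invariant under translation of $\eta^0$ by its whole Cameron--Martin space $L^2(\R)$, and so depends on $x_0$ only. For the same reason it depends on $x_1$ only. By Girsanov's theorem, the law of $(x_0,x_1)$ is equivalent to Lebesgue measure, so the event is trivial.

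Let $\mathcal J=2\gamma+k\,*$, acting on $L^2(0,L)$, so that $\mathcal J\ge\inf J$. By time reversal, $\eta^*=\eta^0-\mathcal Jp$ has the same law on $[0,L]$ as $\eta^0$. For deterministic $g$, the integral $\int_0^Lgp\,dt=\langle\mathcal J^{-1}g,\eta^0-\eta^*\rangle$ is then a difference of two centred Gaussian variables of variance at most $C\|g\|^2$. Hence, for each $r>0$, the event $|\int_0^Lp_te^{-i\omega t}dt|>rL$ has probability exponentially small in $L$.

Given any other solution, replace its free part in \eqref{e:duh} by that of an independent Gibbs initial point with zero past velocity. This changes it by $o(1)$ in $L^2$. The result solves the equation for the Gibbs process with an additional force that is $o(1)$ in $L^2$, so its relative entropy on $[0,L]$ is $o(L)$. By the entropy inequality, the probability of the above event still tends to $0$.
\end{proof}

\section{Construction of a heat engine}\label{s:engine}

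From now on $T_1>T_2$. It is enough to specify $J$ and $S$, since
\begin{equation}\label{e:split}
J_1=\frac{S-T_2J}{T_1-T_2},\qquad J_2=\frac{T_1J-S}{T_1-T_2}.
\end{equation}

\subsection{Finite systems}

A \emph{finite system} is a Markovian realisation of \eqref{GLE} of the form
\begin{equation}\label{e:fin}
dX=\bigl(AX+eN(q)\bigr)dt+H\,dW,\qquad X=(q,p,w)\in\R^2\times\R^d .
\end{equation}
Here $e$ is the unit vector in the direction of $p$, the variable $w$ is a stable linear filter of $p$ and of the noise which acts linearly on $p$, and the range of $H$ is $\{q=0\}$. Every pair $J,S$ of even rational functions, bounded above and away from $0$, arises in this way up to an arbitrarily small change of $S$. One factorises $S$ and then adds a little independent noise to $p$ and $w$. The matrix $A$ is stable because $J>0$.

We use Harris' theorem in the form given by the proof in \cite{HM}. Suppose that a Markov kernel $P$ satisfies $P|\cdot|\le\frac12|\cdot|+K$ with $K\ge1$, and that transition probabilities from any two points of norm at most $5K$ have overlap at least $\iota$. Then it has a unique invariant measure $\pi$, and
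\[
\|P^n(X,\cdot)-\pi\|_{\rm TV}\le C(1+|X|)e^{-\iota n/C}
\]
with an absolute constant $C$.

In particular, under an additional force $\Re(Fe^{i\omega t})$ with $F\in\C$, a finite system has a unique periodic regime. We write $\langle\cdot\rangle$ for the expectation in this regime, averaged over one period, and define the \emph{response}
\[
\CR(F)=\langle 2p\,e^{-i\omega t}\rangle .
\]
Translating time gives $\CR(e^{i\theta}F)=e^{i\theta}\CR(F)$. The mean power supplied by the force is $\frac12|F|^2\phi(|F|)$, where $\phi(F)=\Re\CR(F)/F$ is extended by continuity to $F=0$.

\subsection{Negative absorption}

\begin{proposition}\label{p:engine}
There exist $\omega,\sigma,c_*>0$, $\lambda\in(0,\frac12)$ and a finite system, with $V$ as in Theorem~\ref{t:main}, such that both functions in \eqref{e:split} are bounded away from $0$, $\phi(c_*)<0$, $\phi'(c_*)>0$, and $\phi(F)-\phi(c_*)$ has the sign of $F-c_*$ for all $F\ge0$.
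\end{proposition}

\begin{proof}
\emph{Choice of the baths.} Choose $\omega_2<1<\omega_1=1/\omega_2$ so close to $1$ that $T_1/\omega_1>T_2/\omega_2$ and $\omega:=\omega_1-\omega_2<\omega_2$. Choose an even rational function $T(\xi)$, with values in a compact subset of $(T_2,T_1)$, such that $T(\omega_1)/\omega_1>T(\omega_2)/\omega_2$. For small $\iota>0$, set
\[
\zeta(z)=\frac{z^2+\omega^2}{z^2+z+\omega^2},\qquad Z=z+\frac1z+\iota\zeta,\qquad
\gamma+\tilde k=\iota\zeta+\frac{\omega^2}Z,\qquad S=TJ .
\]
Then $J$ is positive except at $\pm\omega$, where it vanishes, and
\[
Y(z):=z\tilde G(z)=\frac12\Bigl(\frac1{Z-i\omega}+\frac1{Z+i\omega}\Bigr).
\]
The function $G$ still decays exponentially, and $\tilde G(i\omega)$ is real and non-zero.

Put $\mathsf a(\xi)=\int_0^\infty G(t)\sin\xi t\,dt=\Re Y(i\xi)/\xi$. The Gaussian process $G*\eta$ has spectral density $2T(\xi)\mathsf a(\xi)/\xi$. If $\mathsf c$ denotes its covariance, we obtain, after symmetrising under $\xi\mapsto-\xi-\omega$,
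\[
I:=\int_0^\infty G(t)\,\mathsf c(t)\sin\omega t\,dt
=\frac1{2\pi}\int_\R\mathsf a(\xi)\,\mathsf a(\xi+\omega)\Bigl(\frac{T(\xi)}\xi-\frac{T(\xi+\omega)}{\xi+\omega}\Bigr)d\xi .
\]
As $\iota\to0$, $\Re Y$ has Lorentzian peaks of width of order $\iota$ and height of order $1/\iota$ at $\pm\omega_1,\pm\omega_2$. Away from these points it is $O(\iota\xi^2/(1+\xi^4))$. Two peaks meet in the integrand only at $\xi=\omega_2$ and $\xi=-\omega_1$. At both points the bracket is negative, and they contribute an amount of order $-1/\iota$. The rest of the integral is bounded. We fix $\iota$ so that $I<0$.

\emph{Choice of the potential.} Multiplying $q$ by $\sigma$ reduces us to $N(q)=-\lambda\cos q$ and noise $\sigma\eta$. Let the force be $h_t/\tilde G(i\omega)$ with $h_t=r\cos\omega t$. The periodic regime solves
\[
q=q^0-\lambda\,G*\cos q,\qquad q^0=h+\sigma\,G*\eta .
\]
For small $\lambda$ this is a contraction. Its fixed point $q-q^0$ is smooth in $(r,\lambda)$, with bounds that are uniform in $r$ and in the noise.

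Since $\tilde G(i\omega)$ is real, the power supplied is $P(r)=\lambda\langle\dot h\cos q\rangle$. This function is even and vanishes at $0$. The term $\langle\dot h\cos q^0\rangle$ is the average of a derivative and vanishes. Evaluating the Gaussian expectation in the next term, $\lambda^2\langle\dot h\sin q^0\,(G*\cos q^0)\rangle$, gives
\[
\frac{e^{\sigma^2\mathsf c(0)}P(r)}{\lambda^2r^2}=P_0(r)+\sigma^2P_1(r)+O(\sigma^4+\lambda),
\]
where
\[
r^2P_0=\langle\cos h\,(G'*\cos h)\rangle,\qquad
r^2P_1=-\langle\dot h\cos h\,((G\mathsf c)*\sin h)\rangle .
\]
The error bound holds uniformly in $r$, together with two derivatives.

The function $r^2P_0$ is the sum of the squared Fourier coefficients of $\cos h$, weighted by $\Re Y(in\omega)$. Only even $n$ occur, and the weights are positive for even $n\ne0$. Hence $P_0(r)>0$ for $r>0$, $P_0(0)=0$ and $P_0''(0)>0$. On the other hand, $P_1(0)=\omega I/2<0$ and $P_1(r)=O(1/r)$ for large $r$.

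Take $\sigma$ small and then $\lambda\ll\sigma^2$. The left-hand side above is then strictly convex on a fixed interval $[0,r_0]$, positive on a fixed interval $[r_0,r_1]$, and larger than $\sigma^2P_1(0)/3$ beyond $r_1$. It therefore crosses the level $\sigma^2P_1(0)/2$ exactly once, and transversally.

Finally, add a small constant to $J_1$ and $J_2$ and perturb $S$ so as to obtain a finite system. By the contraction argument, $\phi$ changes little in $C^2_{\rm loc}$. Also $\phi(F)=\Re Y(i\omega)+O(1/F)$ uniformly, and $\Re Y\ge0$. The crossing property therefore persists.
\end{proof}

At equal temperatures, the integrand of $I$ is non-negative. The system of Proposition~\ref{p:engine} will be called the \emph{engine}, and is fixed from now on.

\section{The inductive construction}\label{s:ind}

\subsection{Resonators}

Fix a large integer $j_0$ and let $\Sigma_{j_0}$ be the engine. We obtain the finite system $\Sigma_{j+1}$ from $\Sigma_j$ by adding the force $\Re(c_jz_j)$, where the \emph{resonator} $z_j\in\C$ solves
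\begin{equation}\label{e:res}
dz_j=(i\omega+\delta_j\tilde a_j)z_j\,dt+2\delta_jb_j\,p\,dt+\delta_j\varsigma\,dW_j .
\end{equation}
Here $W_j$ is a new planar Wiener process, and
\[
\eps_j=\exp(-e^{\sqrt j}),\qquad\delta_j=\eps_j/\tau_j,\qquad\tilde a_j=a_j+i\eps_j\nu_j .
\]
The numbers $a_j,b_j,c_j\in\C$, the time scale $\tau_j\ge1$, and the real correction $|\nu_j|\le\eps_j^{-1/2}$ will be chosen inductively. For $t\ge0$, the resonator adds
\begin{equation}\label{e:added}
-2\delta_j\Re\bigl(b_jc_je^{(i\omega+\delta_j\tilde a_j)t}\bigr)
\qquad\text{and}\qquad
\frac{|c_j|^2\varsigma^2\delta_j}{2|\Re a_j|}\Re e^{(i\omega+\delta_j\tilde a_j)t}
\end{equation}
to the kernel $k$ and to the covariance of $\eta$, respectively.

For the first resonator we take
\[
\tau_{j_0}=1,\quad c_{j_0}=c_*,\quad b_{j_0}=-1/c_*,\quad a_{j_0}=a_*:=\CR(c_*)/c_*,\qquad \varsigma^2=4T_1|\Re a_*|/c_*^2 .
\]
With this choice, the first function in \eqref{e:added} is positive definite and the second is $T_1$ times the first. This resonator is thus an ordinary part of the hot bath. The later ones are small corrections, for they will satisfy the following.
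\begin{itemize}
\item[\textbf{H0}] For $j>j_0$, one has $a_j=-1$, $\ |b_j|\le2/|a_*c_*|$, $\ |c_j|^2\tau_j\le j^5$, and $\eps_{j-1}^{-1}\le\tau_j/\tau_{j-1}\le\eps_{j-1}^{-3}$.
\end{itemize}
In particular, $\sum_{j>j_0}|c_j|\to0$ as $j_0\to\infty$. We use the maximum norm on state spaces. Constants $C$ depend neither on $j$ nor on $j_0$.

\begin{lemma}\label{l:lin}
Let $j_0$ be large and assume \textbf{H0} up to $j$. The function $G$ of $\Sigma_{j+1}$ satisfies
\[
\int_0^\infty e^{\delta_jt/C}(|G|+|G'|)\,dt\le C .
\]
Under an additional force bounded by $\varphi$, the solution $X_t$ of $\Sigma_{j+1}$ is the sum of a term bounded by $Ce^{-\delta_jt/C}|X_0|$, a term bounded by $C(1+\varphi)$, and a centred Gaussian term. The coordinates of the last term have variance at most $C$, and its $z_j$-coordinate has variance at most $C\delta_j$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_{j_0}$. The first resonator perturbs the existing poles of $\tilde G$ slightly. It creates a conjugate pair of new poles, one of which is $i\omega+\delta(a_*-Y(i\omega))+o(\delta)$, with residues $O(\delta)$. Since $\Re a_*<0\le\Re Y(i\omega)$, the first bound holds for $j=j_0$. The later kernels have total weighted $L^1$ norm at most $C\sum_{l>j_0}|c_l|$, so a Neumann series gives it for all $j$.

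The decomposition now follows from \eqref{e:duh} and \eqref{e:res}. For the last claim, note that the Gaussian part of $p$ has bounded spectral density in the stationary regime, and that the filter in \eqref{e:res} has squared $L^2$ norm $O(\delta_j)$.
\end{proof}

We fix $\rho=2C+3$, with $C$ as in this lemma.

\subsection{The induction hypotheses}

When $j$ is fixed we drop it from the notation. For $|v|\le\rho$, let $\Sigma(v)$ be the system $\Sigma$ with additional force $\Re(cve^{i\omega t})$. Denote its transition probabilities by $P^v_{s,t}$, its periodic regime by $\pi^v_t$, and the corresponding average by $\langle\cdot\rangle_v$. Set
\[
y=2bp\,e^{-i\omega t},\qquad B(v)=av+\langle y\rangle_v .
\]
The vector field $B$ is the averaged drift of the resonator in the rotating frame, and it commutes with rotations. Fluctuations are described by the following quadratic form on real-linear functionals $\ell\colon\C\to\R$:
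\[
Q_v[\ell]=\frac{\varsigma^2|\ell|^2}{2\tau}+\frac1\tau\int_0^\infty\overline{\Cov(\ell y_s,\ell y_{s+t})}\,dt .
\]
The covariance is taken in the periodic regime of $\Sigma(v)$, and the bar is the average in $s$ over a period. The integral is half the asymptotic variance of $\int\ell y\,dt$. Finally, with $B'$ the derivative along the real axis, set
\[
\kappa=1-i\,\frac{\Im B'(1)}{\Re B'(1)},\qquad D=Q_1[\Im(\kappa\,\cdot)] .
\]
The remaining hypotheses involve two constants $n_*$ and $C_0$.
\begin{itemize}
\item[\textbf{H1}] \emph{Mixing.} With $M=\exp(j^{n_*})$, one has for all $|v|\le\rho$
\[
\|P^v_{s,s+t}(X,\cdot)-\pi^v_{s+t}\|_{\rm TV}\le M(1+|X|)e^{-t/(M\tau)} .
\]
\item[\textbf{H2}] \emph{Attracting circle.} One has $B(1)=0$ and $\dfrac{\Re B(r)}{r(1-r)}\ge\dfrac1{C_0}$ on $[0,\rho]$.
\item[\textbf{H3}] \emph{Fluctuations.} One has $Q_0\ge1/C_0$, $\ Q_1\le C_0$, $\ |\kappa|\le C_0$, and $D\ge j^{-5}$.
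\end{itemize}
The engine satisfies \textbf{H1} for large $j_0$ by Harris' theorem. For large $C_0$, it satisfies \textbf{H2} because $\Re B(r)/r=\phi(c_*)-\phi(c_*r)$, and \textbf{H3} because $\varsigma>0$.

For $\beta\in\C$, consider on the circle the generator
\[
\CI_\beta=\partial_\theta^2+\Im(\beta e^{-i\theta})\,\partial_\theta .
\]
Its invariant probability measure is $\mu_\beta\propto\exp(\Re\beta e^{-i\theta})\,d\theta$. We put $\Lambda(\beta)=\int e^{i\theta}d\mu_\beta$. This function commutes with rotations, and for real $R>0$ one has
\begin{equation}\label{e:Lambda}
\Lambda(R)\ge C^{-1}\min\{R,1\},\qquad0\le1-\Lambda(R)\le C/R,\qquad0\le\Lambda'(R)\le C/R^2 .
\end{equation}

\begin{proposition}\label{p:ind}
For suitable $C_0$ and $n_*$ and for all large $j_0$, the parameters can be chosen so that \textbf{H0}--\textbf{H3} hold for all $j\ge j_0$. Furthermore, as $j\to\infty$,
\begin{itemize}
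\item[(i)] $b_j$ converges to some $b_\infty\ne0$;
\item[(ii)] in $\Sigma_{j+1}(v)$, one has $\langle y\rangle_v=\Lambda(j^2v)+o(1)$ uniformly over $|v|\le\rho$;
\item[(iii)] in the stationary regime of $\Sigma_{j+1}$, one has $|z_j|\to1$ in probability.
\end{itemize}
\end{proposition}

\section{Analysis of one step}\label{s:step}

This section proves Proposition~\ref{p:ind}. We assume \textbf{H0}--\textbf{H3} up to $j$. We write $\Sigma=\Sigma_j$, with variable $X$, and $\Sigma'=\Sigma_{j+1}$, with variable $X'=(X,z)$.

We need to keep track of how the constants depend on $j$. The letter $\Pol$ denotes a quantity bounded by $j^n$, and $\Exp$ a quantity bounded by $\exp(j^n)$. In both cases $n$ is independent of $j$ and $j_0$. \emph{The exponent in $\Exp$ may depend on $n_*$, but the exponent in $\Pol$ and the constants $C$ may not.} The integer $j_0$ is chosen last. For each fixed $s>0$, the product $\Exp\eps^s$ is smaller than any fixed power of $1/j$. We write $\mathsf W$ for a fixed power of $1+|X|$.

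Set
\[
\tau'=\frac\tau{\eps^2D},\qquad u=-\frac{\eps cD}{\kappa\tilde a},\qquad\text{so that}\quad|u|^2\tau'=\frac{|c|^2\tau D}{|\kappa\tilde a|^2}\le\Pol .
\]
We study $\Sigma'$ under the additional force $\Re(u\beta e^{i\omega t})$, where $|\beta|\le\rho j^2$. In terms of $v=e^{-i\omega t}z+u\beta/c$, its space-time generator $\CL'$ is given by
\begin{equation}\label{e:gen}
\tau\CL'=\tau\CL_v+\eps(av+y)\cdot\nabla+\eps^2\Bigl(\bigl(i\nu v+D\beta/\kappa\bigr)\cdot\nabla+\frac{\varsigma^2}{2\tau}\Delta\Bigr).
\end{equation}
Here $\CL_v$ is the space-time generator of $\Sigma(v)$, the operators $\nabla$ and $\Delta$ act on $v$, and complex numbers are viewed as planar vectors. We will see that, on the time scale $\tau'$, the phase of $v$ is governed by $\CI_\beta$.

\subsection{Averaging}

Call a smooth function $g(X,t,v)$, defined for $|v|\le\rho$ and $2\pi/\omega$-periodic in $t$, \emph{tame} if $|\nabla^lg|\le\Exp\mathsf W$ for each fixed $l\ge0$. Only finitely many values of $l$ will be used.

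\begin{lemma}\label{l:pois}
If $g$ is tame, then $\langle g\rangle_v$ is tame, and so is the solution $\Psi$ of
\[
-\tau\CL_v\Psi=g-\langle g\rangle_v,\qquad\langle\Psi\rangle_v=0 .
\]
\end{lemma}

\begin{proof}
By Girsanov's formula, Lemma~\ref{l:lin} and the bound $|c|^2\tau\le\Pol$, one has
\[
|\nabla^lP^v_{s-t,s}g|\le\Exp\mathsf W(1+t/\tau)^{l/2}.
\]
By \textbf{H1} and the moment bounds, $P^v_{s-t-\tau,s}g-P^v_{s-t,s}g$ is bounded by $\Exp\mathsf We^{-t/(\Exp\tau)}$. Interpolating between the two estimates, we get a bound of the second type for each $v$-derivative of this difference. Summing over $t+\tau\mathbf N$ shows that $\pi^v_sg$ is tame and that
\[
|\nabla^l(P^v_{s,s+t}g-\pi^v_{s+t}g)|\le\Exp\mathsf We^{-t/(\Exp\tau)} .
\]
The solution is $\Psi=\tau^{-1}\int_0^\infty(P^v_{s,s+t}g-\pi^v_{s+t}g)\,dt+\psi(s,v)$, where $\psi$ is periodic with mean zero and $-\tau\partial_s\psi=\pi^v_sg-\langle g\rangle_v$. It is smooth by hypoellipticity.
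\end{proof}

We now use perturbed test functions, as in \cite{PSV}. Let $\Psi$ be the solution for $g=y$ and define, for functions of $v$,
\[
\CA g=\bigl\langle(av+y)\cdot\nabla(\Psi\cdot\nabla g)\bigr\rangle_v+\frac{\varsigma^2}{2\tau}\Delta g,\qquad
\CA_\beta=\CA+(i\nu v+D\beta/\kappa)\cdot\nabla .
\]
The operator $\CA$ has tame coefficients and principal part $Q_v$. It commutes with rotations, since a rotation of $v$ amounts to a translation of time. By \textbf{H2}, the phase
\[
\Theta(re^{i\theta})=\theta-\int_1^r\frac{\Im B(s)}{s\,\Re B(s)}\,ds
\]
has derivatives bounded by $\Exp$ for $\frac12\le r\le2$. It satisfies $B\cdot\nabla\Theta=0$ and $w\cdot\nabla\Theta(e^{i\theta})=\Im(\kappa we^{-i\theta})$. We choose
\[
\nu=-\CA\Theta(1),
\]
so that $|\nu|\le\Exp$. This cancels the mean drift of the phase and gives
\begin{equation}\label{e:circle}
\CA_\beta(h\circ\Theta)=D\,\CI_\beta h\qquad\text{on the circle }|v|=1 .
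\end{equation}

Let $g(v)$ be smooth, and constant on a neighbourhood of $\{|v|\ge\rho\}$. Write $\|g\|_l$ for its $C^l$ norm. Put $g_1=\Psi\cdot\nabla g$, let $g_2$ be obtained from $(av+y)\cdot\nabla g_1$ by Lemma~\ref{l:pois}, and set $\hat g=g+\eps g_1+\eps^2g_2$. By \eqref{e:gen},
\begin{equation}\label{e:avg}
\begin{aligned}
|\hat g-g|&\le\Exp\mathsf W\bigl(\eps\|g\|_1+\eps^2\|g\|_2\bigr),\\
\bigl|\tau\CL'\hat g-\eps B\cdot\nabla g-\eps^2\CA_\beta g\bigr|&\le\Exp\mathsf W\bigl(\eps^3\|g\|_3+\eps^4\|g\|_4\bigr).
\end{aligned}
\end{equation}

\subsection{Concentration near the circle}

For the rest of this section, $L=\tau/\eps^2=D\tau'$.

\begin{lemma}\label{l:conc}
Let $\mu$ be either the period average of the periodic regime of the forced system $\Sigma'$, or its mean occupation measure on $[0,L]$ for a starting point with $|X'_0|\le\Pol$. Then, with $r=|v|$,
\[
\mu\bigl(\min\{1,|r-1|\}\bigr)\le\Exp\sqrt\eps,\qquad
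\mu\bigl(r^2(r-1)^2\mathbf 1_{r\le\rho-1}\bigr)\le C\eps .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{l:lin} gives $\mu(\mathsf W)\le\Pol$. It also gives $\mu(r>\rho-1)\le\Pol\eps$, because the transient lasts for a time at most $\Pol/\delta=\Pol\eps L$. By Dynkin's formula and \eqref{e:avg},
\begin{equation}\label{e:dyn}
\bigl|\mu(B\cdot\nabla g+\eps\CA_\beta g)\bigr|\le2\eps\|g\|_0+\Exp\bigl(\eps^2\|g\|_3+\eps^3\|g\|_4\bigr).
\end{equation}

First take $g=(r^2-1)^2$ for $r\le\rho-1$, extended monotonically to a constant. By \textbf{H2},
\begin{equation}\label{e:quartic}
\mu\bigl(r^2(r-1)^2\mathbf 1_{r\le\rho-1}\bigr)\le C\eps\bigl(1+\mu|\CA_\beta g|\bigr)\le\Exp\eps .
\end{equation}

To exclude concentration at the origin, take $g=\log(r^2+\eps)$ for $r\le\frac14$, extended monotonically to a constant for $r\ge\frac12$. Then $B\cdot\nabla g\ge0$ everywhere, $\|g\|_0\le C|\log\eps|$, and $\|g\|_l\le C\eps^{-l/2}$ for $l\ge1$. The form $Q_0$ is a multiple of the identity by symmetry, and $|Q_v-Q_0|\le\Exp r$. For $r\le\frac14$, one has $\Delta g=4\eps/(r^2+\eps)^2$, and therefore
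\[
B\cdot\nabla g+\eps\CA_\beta g\ge\frac1C\Bigl(\frac{r^2}{r^2+\eps}+\frac{\eps^2}{(r^2+\eps)^2}\Bigr)-\Exp\sqrt\eps\ge\frac1{2C}.
\]
Elsewhere the left-hand side is at least $-\Exp\eps$. Hence \eqref{e:dyn} yields $\mu(r\le\frac14)\le\Exp\sqrt\eps$, and the first claim follows.

Now return to \eqref{e:quartic}. The test function used there has vanishing gradient on the unit circle, so \textbf{H3} gives $|\CA_\beta g|\le C+\Exp\min\{1,|r-1|\}$. The first claim then implies the second.
\end{proof}

\subsection{Coupling construction}

The exponent of $\Pol$ in the next lemma does not depend on $n_*$. This is what allows the induction to continue with a fixed value of $n_*$.

\begin{lemma}\label{l:mix}
Uniformly over $|\beta|\le\rho j^2$ and over the starting time, the law of $\Sigma'$ after time $t$ is within total variation distance $M'(1+|X_0'|)e^{-t/(M'\tau')}$ of the periodic regime, where $M'\le e^{\Pol}$.
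\end{lemma}

\begin{proof}
Let $L_*\in[3L,4L]$ be a multiple of the period. Lemma~\ref{l:lin} gives $\E|X'_{L_*}|\le\frac12|X'_0|+\Pol$. By Harris' theorem, it suffices to show that the laws at time $L_*$ from two points of norm at most $\Pol$ have overlap at least $e^{-\Pol}$.

We may assume that $\beta=0$. Indeed, $|u\beta|^2L_*\le\Pol$, so the density of the unforced law with respect to the forced one has second moment at most $e^{\Pol}$. By Cauchy--Schwarz, overlap $\iota$ without the force implies overlap $\iota^2e^{-\Pol}$ with it. The unforced system is autonomous, and we couple two copies $(X,z)$ and $(\bar X,\bar z)$ in three stages.

\emph{Stage 1: aligning the phases.} Run the copies independently. By Lemma~\ref{l:conc}, there is a deterministic time in $[0,L]$ at which, with probability at least $\frac12$, both have norm at most $\Pol$ and both $|z|$ and $|\bar z|$ are within $C\sqrt\eps$ of $1$. From such a starting point, \eqref{e:res} gives
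\begin{equation}\label{e:slow}
\|e^{-i\omega t}z_t-z_0\|_{L^2}\le\Pol\eps^{3/4}\qquad\text{for }t\le\tau\eps^{-1/4} .
\end{equation}
Advance the second copy alone by the time $s\in[0,2\pi/\omega)$ for which $e^{i\omega s}\bar z$ has the same argument as $z$. With conditional probability at least $\frac12$, the norms are still at most $\Pol$ and now $|z-\bar z|\le C\sqrt\eps$.

\emph{Stage 2: coupling the fast variables.} Reset the clocks and run both copies for the time $\tau\eps^{-1/4}$. By \eqref{e:slow}, the laws of the paths of $X$ and of $\bar X$ have relative entropy at most
\[
C|c|^2\,\eps\,\tau\eps^{-1/4}\le\Pol\eps^{3/4}
\]
with respect to solutions of one and the same system $\Sigma(z_0)$. By \textbf{H1}, that system forgets its initial condition long before the time $\tau\eps^{-1/4}$. We can thus couple the copies so that, with probability at least $\frac12$, they end with $X=\bar X$, with $|z-\bar z|\le C\sqrt\eps$, and with norms at most $\Pol$.

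\emph{Stage 3: removing the time lag.} Reset the clocks again. It remains to show that the law of the first copy at time $L+s$ and the law of the second at time $L$ have overlap at least $e^{-\Pol}$. Both copies will then have run for the same total time, and they can be continued together up to $L_*$. We spread the lag over a long interval, as in the Mermin--Wagner argument \cite{MW}.

Let $A,H$ be the matrices of $\Sigma'$ in \eqref{e:fin}. Put $\vartheta(t)=t+s\min\{1,2t/L\}$ and $Z_t=X'_{\vartheta(t)}$. Writing $Z^q$ for the position coordinate, we have, for some Wiener process $\tilde W$,
\[
dZ=\dot\vartheta\bigl(AZ+eN(Z^q)\bigr)dt+\dot\vartheta^{1/2}H\,d\tilde W .
\]
Define $\Xi$ by $\Xi_0=(0,\bar z_0-z_0)$ and
\[
d\Xi=A\Xi\,dt+(1-\dot\vartheta)\bigl(AZ+eN(Z^q)\bigr)dt+(1-\dot\vartheta^{1/2})H\,d\tilde W .
\]
Then $Z+\Xi$ starts at $\bar X'_0$ and solves $\Sigma'$ with an additional non-anticipating force of size at most $C|\Xi^q|$. We bound $\Xi^q$ with the help of Lemma~\ref{l:lin}.

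The initial value of $\Xi$ acts through the force $\Re\bigl(ce^{(i\omega+\delta\tilde a)t}(\bar z_0-z_0)\bigr)$. It contributes at most $C|c|^2\eps/\delta\le\Pol$ to $\int|\Xi^q|^2dt$. The drift input has size $\Pol/L$ in $L^2$ in each coordinate. An input in the coordinate $z_l$ is transmitted to $q$ by a kernel of $L^1$ norm at most $C|c_l|/\delta_l$, and by \textbf{H0},
\[
\sum_{l\le j}|c_l|/\delta_l\le\Pol\sqrt\tau/\eps=\Pol\sqrt L .
\]
For the coordinates of the engine, the corresponding norm is at most $C$. The martingale input contributes $O(1/L)$ in $L^2$. Altogether, $\E\int_0^L|\Xi^q|^2dt\le\Pol$.

All inputs vanish after time $L/2$, so $\|\Xi_{L-1}\|_{L^2}\le\Pol e^{-1/(C\eps)}$. The range of $H$ is $\{q=0\}$ and $\dot q=p$, so we can steer $\Xi$ to $0$ during $[L-1,L]$ by a Cameron--Martin shift of norm at most $\Pol|\Xi_{L-1}|/\delta$. This is negligible because $\delta\ge\eps^{3j}$.

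The modified process equals $X'_{L+s}$ at time $L$, and its law has relative entropy at most $\Pol$ with respect to that of the second copy. The overlap is therefore at least $e^{-\Pol}$.
\end{proof}

\subsection{Diffusion of the phase}

For a real-linear functional $\ell$, let $h$ solve $-\CI_\beta h=\ell(e^{i\theta}-\Lambda(\beta))$ and set $Q^\circ_\beta[\ell]=\int(h')^2d\mu_\beta$.

\begin{lemma}\label{l:diff}
Let $|\beta|\le\rho j^2$ and $|\ell|\le1$. In the periodic regime of $\Sigma'$, the process $y^\circ=-y/a$ satisfies
\[
\langle y^\circ\rangle=\Lambda(\beta)+O(\Exp\eps^{1/4}),\qquad
\frac1{\tau'}\int_0^\infty\overline{\Cov(\ell y^\circ_s,\ell y^\circ_{s+t})}\,dt=Q^\circ_\beta[\ell]+O(\Exp\eps^{1/4}).
\]
\end{lemma}

\begin{proof}
Let $\chi(r)$ be a cutoff supported in $[\frac12,2]$, equal to $1$ near $r=1$, and monotone on either side of $1$. Then $B\cdot\nabla\chi\ge0$ by \textbf{H2}. Since $\langle\CL'\hat\chi\rangle=0$ and $\CA_\beta\chi$ vanishes near the unit circle, \eqref{e:avg} and Lemma~\ref{l:conc} give $\langle B\cdot\nabla\chi\rangle\le\Exp\eps^{3/2}$.

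Given a fixed smooth function $\varphi$ on the circle, let $h$ be the solution of $-\CI_\beta h=\varphi-\mu_\beta(\varphi)$ with mean zero. Its explicit form shows that $\|h\|_4\le\Exp$. Take $g=\chi\cdot(h\circ\Theta)$, so that $B\cdot\nabla g=(h\circ\Theta)\,B\cdot\nabla\chi$. By \eqref{e:circle}, \eqref{e:avg} and Lemma~\ref{l:conc},
\begin{equation}\label{e:approx}
\varphi(\arg v)-\mu_\beta(\varphi)=-\tau'\CL'\hat g+\mathcal E,\qquad\langle|\mathcal E|\rangle\le\Exp\sqrt\eps .
\end{equation}
We also have $\langle\mathcal E^2\rangle\le\Exp\eps^{-2}$. Averaging gives $\langle\varphi(\arg v)\rangle=\mu_\beta(\varphi)+O(\Exp\sqrt\eps)$.

By Lemma~\ref{l:lin}, the event $|v|>\rho$ has probability at most $Ce^{-1/(C\eps)}$ and can be ignored. For $\varphi=\ell e^{i\theta}$, we may therefore replace $\varphi(\arg v)$ by $\ell v$ in \eqref{e:approx}. This proves the first claim with $v$ in place of $y^\circ$. With $t_1=\tau'\eps^{-1/4}$, Dynkin's formula gives
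\[
\frac1{\tau'}\int_0^{t_1}\overline{\Cov(\ell v_s,\ell v_{s+t})}\,dt
=\overline{\Cov(\ell v_s,\hat g_s)}-\overline{\Cov(\ell v_s,\hat g_{s+t_1})}+O(\Exp\eps^{1/4}).
\]
By Lemma~\ref{l:mix}, the second term on the right and the integral over $[t_1,\infty)$ are negligible. Since $\E v_s$ varies by $O(\delta)$ over a period, the first term is the covariance of $\varphi$ and $h$ under $\mu_\beta$, up to $O(\Exp\sqrt\eps)$. Here we used \eqref{e:approx} for the functions $h$ and $\varphi h$. That covariance is $Q^\circ_\beta[\ell]$, so the second claim also holds for $v$.

To pass from $v$ to $y^\circ$, integrate the equation for $v$:
\[
\int_0^ty\,ds=-\tilde a\int_0^tv\,ds-\frac{\eps D\beta}\kappa\,t-\varsigma\int_0^te^{-i\omega s}dW_j+\frac{v_t-v_0}\delta .
\]
The last three terms change the mean per unit time by at most $\Pol\eps$. They change the asymptotic standard deviation by at most $\varsigma\le C\eps\sqrt{\tau'}$.
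\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Proposition~\ref{p:ind}]
Put $R=j^2$ and define
\[
\tau_{j+1}=\tau',\qquad c_{j+1}=Ru,\qquad a_{j+1}=-1,\qquad b_{j+1}=b/\langle y\rangle\big|_{\beta=R} .
\]
Then $\Sigma_{j+1}(v)$ is the system $\Sigma'$ with $\beta=Rv$. Lemma~\ref{l:mix} gives \textbf{H1} at level $j+1$, provided that $n_*$ is at least the exponent appearing there. This fixes $n_*$.

By the choice of $b_{j+1}$, one has $B_{j+1}(1)=0$, and $B_{j+1}(0)=0$ by symmetry. Lemma~\ref{l:diff} shows that $B_{j+1}$ is uniformly within $\Exp\eps^{1/4}$ of
\[
B^\circ(v)=\Lambda(Rv)/\Lambda(R)-v .
\]
Lemma~\ref{l:pois} now applies to $\Sigma_{j+1}$ and bounds $\|B_{j+1}\|_4$ by $\Exp$. By interpolation, $\|B_{j+1}-B^\circ\|_2\le\Exp\eps^{1/8}$. For large $R$, \eqref{e:Lambda} gives $B^\circ(r)\ge r/2$ on $[0,\frac12]$ and $(B^\circ)'=-1+O(1/R)$ on $[\frac12,\rho]$. The quotient in \textbf{H2} is a second divided difference, so it is controlled by the $C^2$ norm. Hence \textbf{H2} holds with a constant depending only on $\rho$, and $\kappa_{j+1}=1+O(\Exp\eps^{1/8})$.

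Lemma~\ref{l:diff} also shows that the new form $Q_v$ is $\Lambda(R)^{-2}Q^\circ_{Rv}+O(\Exp\eps^{1/4})$. One has $Q^\circ_0[\ell]=|\ell|^2/2$. For $\ell=\Re$ and $\beta=R$, the function $h$ is even, and for $\theta\in[0,\pi]$,
\[
|h'(\theta)|=\Bigl|\int_\theta^\pi(\cos s-\Lambda(R))\,e^{R(\cos s-\cos\theta)}ds\Bigr|\le2\pi .
\]
For $\ell=\Im$, we use the variational formula $Q^\circ_R[\Im]=\sup_h\mu_R(h\sin)^2/\mu_R(h'^2)$ and the identity $\mu_R(h\sin)=\mu_R(h')/R$. Cauchy--Schwarz and the choice $h=\sin$ give
\[
\Lambda(R)^2R^{-2}\le Q^\circ_R[\Im]\le R^{-2}.
\]
Thus \textbf{H3} holds at level $j+1$ with an absolute constant, and
\[
\tfrac12R^{-2}\le D_{j+1}\le(1+Cj^{-2})R^{-2}.
\]
We fix $C_0$ larger than the constants just found and than those of the engine. It does not depend on $n_*$.

It remains to check \textbf{H0}. The bound on $\tau_{j+1}/\tau_j$ follows from \textbf{H3}. Since $b_{j+1}=-(b_j/a_j)(1+O(j^{-2}))$, the bound on $b_j$ holds, and so does (i). Finally, put $\Gamma_j=|c_j|^2\tau_jD_j$. Then
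\[
|c_{j+1}|^2\tau_{j+1}=\frac{R^2\Gamma_j}{|\kappa_j\tilde a_j|^2},\qquad
\Gamma_{j+1}\le\frac{(1+Cj^{-2})\,\Gamma_j}{|\kappa_j\tilde a_j|^2}.
\]
One has $|\kappa_j\tilde a_j|\ge|\Re a_j|$, which equals $1$ for $j>j_0$. Therefore $\Gamma_j\le C$ for all $j$, and $|c_{j+1}|^2\tau_{j+1}\le Cj^4\le(j+1)^5$. This closes the induction. Claims (ii) and (iii) follow from Lemmas~\ref{l:diff} and \ref{l:conc}.
\end{proof}

\section{Proof of the main result}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Add all the resonators to the engine, and define the two baths by \eqref{e:split}. The first resonator only increases $J_1$. By \eqref{e:added}, the others change $k_1$ and $k_2$ by at most $C\sum_{j>j_0}|c_j|$ in $L^1$. Hence \textbf{A1} holds if $j_0$ is large.

By \textbf{H0}, $\log\tau_j\ge\sum_{j_0\le l<j}e^{\sqrt l}$, so that $\log(1/\eps_j)=o(\log\tau_j)$. It follows that
\[
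|c_j|\le j^{5/2}\tau_j^{-1/2}=\delta_j^{1/2-o(1)} .
\]
For $0<\alpha<3/2$, the contribution of the resonators to $|k_m(t)|$ is therefore at most
\[
C\sum_j|c_j|\delta_je^{-\delta_j|t|/C}\le C_\alpha|t|^{-\alpha}\sum_j|c_j|\delta_j^{1-\alpha},
\]
and the last sum converges. This proves \eqref{e:decay}.

\emph{Claim 1.} Let $0\le r\le\rho/\sup_j|b_j|$, and start from the past $p_s=r\cos\omega s$. The solution is described by the engine and all the equations \eqref{e:res}. Their initial values are obtained by filtering the past of $p$ and of the noises, so that $z_j(0)=b_jr+O(\sqrt{\eps_j})$ in $L^2$.

Put $t_j=\tau_j\eps_j^{-1/4}$. As in \eqref{e:slow}, one has $e^{-i\omega t}z_j(t)=b_jr+O(\sqrt{\eps_j})$ in $L^2$ for $t\le t_j$. All the $z_l$ are bounded in $L^2$, and $\sum_{l>j}|c_l|\le\Pol\sqrt{\eps_j/\tau_j}$ by \textbf{H0}. On $[0,t_j]$, the total force of the resonators $l\ge j$ is thus within $\Pol\sqrt{\eps_j/\tau_j}$ of $\Re(c_jb_jre^{i\omega t})$ in $L^2$. Consequently, the law of $x$ on $[0,t_j]$ has relative entropy at most $\Pol\eps_j^{3/4}$ with respect to that given by $\Sigma_j(b_jr)$.

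By \textbf{H1}, the latter system is close to its periodic regime after a time $o(t_j)$. If $r>0$, the moment bounds and Proposition~\ref{p:ind} then yield
\[
\frac2{t_j}\int_0^{t_j}\E p_t\,e^{-i\omega t}dt=\frac{\Lambda\bigl((j-1)^2b_jr\bigr)}{b_j}+o(1)\longrightarrow\frac1{|b_\infty|}=:A_* .
\]
If the law of $x_t$ converged, so would $\E p_t$, and this limit would be $0$.

\emph{Claim 2.} Consider the periodic regimes of $\Sigma_j(1)$. Their kernels converge in $L^1$ and their additional forces tend to $0$. By compactness, a subsequence converges to a $2\pi/\omega$-periodic state of \eqref{GLE}. Since $B_j(1)=0$, this state satisfies $\langle2pe^{-i\omega t}\rangle=1/b_\infty$, so it is not stationary.

\emph{Claim 3.} The comparison made for Claim 1 also applies with $r=0$. It shows that, for the solution started at rest, the laws of $x_{t_j/2+\cdot}$ have the same limit points as the stationary regimes of $\Sigma_j$. Any such limit point is a steady state. The covariances of $p$ converge along the corresponding subsequence, so its spectral measures converge weakly.

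In the stationary regime of $\Sigma_{j+1}$, the variable $z_j$ is, up to $o(1)$ in $L^2$, obtained from $p$ by the filter with transfer function $2\delta_jb_j/(i(\xi-\omega)-\delta_j\tilde a_j)$. This function is bounded by $C$ and tends to $0$ uniformly outside any neighbourhood of $\omega$. By Proposition~\ref{p:ind}(iii), the limiting spectral measure gives mass at least $1/C$ to every closed neighbourhood of $\omega$. It therefore has an atom at $\omega$, and the covariance of $p$ does not decay.

\emph{Claim 4.} Let $x^1,x^2$ be independent copies of the periodic state of Claim 2, and let $U$ be independent and uniform on $[0,2\pi/\omega)$. For each $s\in[0,2\pi/\omega)$, the process $(x^1_{t+U},x^2_{t+U+s})$ is a steady state of the two-dimensional equation. The Fourier coefficient at frequency $\omega$ of the cross-correlation of its two momenta is $e^{i\omega s}A_*^2/4$. These steady states are therefore distinct.
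\end{proof}

We end with some questions that our construction does not settle.

\subsection{Solutions started at rest}

Such a solution chooses its phase at random, and its law may well converge. Theorem~\ref{t:main} only says that the limit, if it exists, is not mixing. We do not know whether other kernels satisfying \textbf{A1} can prevent convergence from rest.

\subsection{The critical exponent and robustness}

Kernels of exact order $t^{-3/2}$ are covered neither by Theorem~\ref{t:main} nor by Theorem~\ref{t:fast}. Also, our baths are tuned, through $\nu_j$ and $b_j$, so that every resonance sits at the frequency of the oscillation. We do not claim that the phenomenon survives arbitrary small perturbations of the kernels.

\subsection{Other potentials and baths}

The induction uses only \textbf{A2} and the conclusion of Proposition~\ref{p:engine}. It is natural to expect that every anharmonic potential admits baths for which that conclusion holds. The white component of the noise was used for the changes of measure, and baths with a high-frequency cutoff would require a modification of those steps.

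\end{document}
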